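\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\def\<{\langle}
\def\>{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Rational $gl(N)$ vertex model on the rectangular lattice:\\ free energy for arbitrary boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the vertex model with $N$ colours built from the rational $gl(N)$ R-matrix, in the regime $c=a+b$. For every $N$ we compute its free energy at all colour densities and in all external fields, and we deduce the free energy of a large rectangle with arbitrary fixed boundary conditions. The answer is expressed through a convex variational problem for one scalar function, with a Lagrangian built from a theta function and independent of $N$. It comes from a finite size result: the leading eigenvector of the model is a Bethe vector of a dual Gaudin model, whose roots are real and minimize a strictly convex energy. No hypothesis on Bethe roots is used.
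\end{abstract}

\section{Introduction}

The bulk free energy of a model with an ice rule depends on its boundary conditions. For the six vertex model this was seen by comparing Lieb's periodic solution \cite{Lieb} with the asymptotics \cite{KZ} of the Izergin--Korepin determinant for domain walls \cite{Kor,Ize}. Belliard, Pimenta and Slavnov \cite{BPS} extended the determinant, for rational weights, to a rectangle with four arbitrary constant walls. Its thermodynamic limit was studied in \cite{CB}, and a reflecting end was added in \cite{BP}. Both \cite{BPS} and \cite{BP} end by asking about models of higher rank.

General boundary conditions are not expected to give determinants. They are expected to be governed by a variational principle \cite{ZJ,PR}, in which the free energy is the minimal integral of a surface tension. Solving a model for all boundary conditions then means proving this principle and computing the surface tension at every slope. This has been done for dominoes \cite{CKP} and for the five vertex model \cite{GKW}. For the six vertex model, the classical solution in external fields \cite{SYY} assumes that the Bethe roots condense on a complex arc. Rigorous results include a variational principle in the monotone regime \cite{LT} and the free energy when the roots are real \cite{DKKMT}. Limit shapes for domain walls have been announced for $\Delta\le1/2$, $\Delta\ne-1$ \cite{Buf}.

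Much less is known in higher rank. The nested Bethe ansatz \cite{Sut,KR} has real roots in zero field, but in a general field one has to locate $N-1$ interacting families of complex roots. This has been achieved only in special situations, such as square--triangle tilings \cite{Kal}. To our knowledge, no formula valid at all slopes has been proposed for the $gl(N)$ model with $N\ge3$. There is also a second obstacle. The height function is vector valued, so configurations cannot be glued by taking maxima and minima.

Here we overcome both obstacles for the rational $gl(N)$ model with $c=a+b$, which is the vertex model of the antiferromagnetic $SU(N)$ chain. Theorem~\ref{th:field} gives the free energy in arbitrary fields. Theorem~\ref{th:bc} gives the free energy and the large deviations for every convergent sequence of fixed boundary conditions, including all domain walls with several colours. Both rest on Theorem~\ref{th:finite}, an exact formula for the leading eigenvalue on a finite lattice.

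Our starting point is the duality between the XXX chain and the trigonometric Gaudin model \cite{TV,MTV}, in its version for exterior powers \cite{TU,Uva}. We use the weight function of Schechtman and Varchenko \cite{SV}. The exchange relation that we need is a form of the dynamical difference equations of \cite{MaV,MuV}, and we prove it directly. The new observation is that the dual Bethe equations have a real solution whose sign alternates from one level of nesting to the next. This solution minimizes a convex function, its Bethe vector is positive, and on a large lattice its roots form a slowly deformed crystal. A positive critical point plays a similar role in Rietsch's work on quantum cohomology \cite{Rie}. Variational principles without a scalar height function were obtained for other models in \cite{KL,CSW}.

The plan is the following. Section~\ref{sec:model} defines the model and states the results. In Section~\ref{sec:dual} we construct the leading eigenvector, and in Section~\ref{sec:limit} we pass to the thermodynamic limit. Fixed boundary conditions are treated in Section~\ref{sec:bc}, and Section~\ref{sec:conc} discusses what remains open. Appendices~\ref{app:weight} and~\ref{app:row} contain the algebraic and combinatorial lemmas.

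\bigskip
\textbf{Notation.} The standard basis of $\RR^N$ is $e_1,\dots,e_N$, and $\cS$ is its convex hull. Vectors are compared coordinatewise, and distances are taken in the supremum norm. We put $x_\pm=\max(\pm x,0)$. A bar denotes a finite set of variables, $\Delta(\bar u)$ is the Vandermonde product, and $\Pi(\bar u,\bar z)=\prod_{u\in\bar u,z\in\bar z}(u-z)$. We use the convex functions
\begin{equation}\label{funcs}
\varphi(x)=\log(1+e^{-x}),\quad \psi(x)=-2\log(1-e^{-x})\ \ (x>0),\quad
T(q)=\sum_{i\ge0}(q+i)_-+\sum_{i<0}(q+i)_+ .
\end{equation}
The function $T$ equals $q(q-1)/2$ at the integers and is linear between them.

\section{Partition function and free energy}\label{sec:model}

\subsection{R-matrix and height function}

Let $|1\>,\dots,|N\>$ be the colours. For $0\le\beta<1$ put
\begin{equation}\label{R}
\check R(\beta)|i,i\>=(1-\beta)|i,i\>,\qquad \check R(\beta)|i,j\>=|i,j\>+\beta|j,i\>\quad(i\ne j).
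\end{equation}
Up to signs this is the rational R-matrix $R(u)=u+P$, where $P$ is the permutation. Indeed, let $\sgn(w)=(-1)^{\#\{i<j\,:\,w_i>w_j\}}$ for a word $w$. In the basis $\sgn(w)|w\>$, the operator $PR(-\beta)=1-\beta P$ on two adjacent letters has the matrix \eqref{R}.

Fix $0<b<1$, $a=1-b$ and $c=1$. A \emph{configuration} on the $m\times n$ rectangle is a height function
\[
H:\{0,\dots,m\}\times\{0,\dots,n\}\to\ZZ^N
\]
such that every $x$-step $H(x+1,y)-H(x,y)$ and every $y$-step $H(x,y+1)-H(x,y)$ is one of the $e_k$. We call $k$ the colour of the step. Heights are taken up to a constant, and we normalize $H(0,0)=0$.

The steps cross the edges of the usual lattice, and the unit squares correspond to its vertices. A square has weight $a$ if its four steps have the same colour, weight $b$ if $H(x+1,y)\ne H(x,y+1)$, and weight $1$ otherwise. This is the entry of $\check R(b)$ from the colours (bottom, right) to the colours (left, top). For $N=2$ we get the six vertex model with $\Delta=-1$.

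A \emph{boundary condition} $\partial$ is the restriction of some configuration to the boundary of the rectangle. The partition function $Z(\partial)$ is the sum, over all configurations with this restriction, of the product of the weights of the squares.

\subsection{Operator formalism}

Take a length $L$, inhomogeneities $b_1,\dots,b_{L-1}\in[0,1)$ and a twist $\tau\in\RR^N$. Set $b_L=0$. The twisted monodromy matrix acts on words of length $L$ by
\begin{equation}\label{K}
K=\Gamma\,\check R_{12}(b_1)\cdots\check R_{L-1,L}(b_{L-1}),\qquad
\Gamma|w_1\dots w_L\>=e^{\tau_{w_1}}|w_2\dots w_Lw_1\>.
\end{equation}
It preserves the \emph{sector} $\ell=(\ell_1,\dots,\ell_N)$, spanned by the words with $\ell_k$ letters $k$.

The homogeneous rectangle corresponds to
\begin{equation}\label{hom}
L=m+n,\qquad b_1=\dots=b_m=b,\qquad b_{m+1}=\dots=b_L=0 .
\end{equation}
Then each application of $K$ adds one row of $m$ squares, and $K^n$ is the twisted matrix of partition functions:
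\begin{equation}\label{Kn}
\<\text{top},\text{left}|K^n|\text{bottom},\text{right}\>=e^{\tau\cdot H(0,n)}Z(\partial).
\end{equation}
We write $\Lambda$ for the spectral radius of $K^n$ in the sector $\ell$.

\subsection{The free energy}

For $q\in\RR$ and $\rho>0$ define
\begin{equation}\label{L}
\cL(q,\rho)=\rho\log\prod_{i\ge1}\frac{(1+e^{-(i-1+q)/\rho})(1+e^{-(i-q)/\rho})}{(1-e^{-i/\rho})^2}
=\rho\log\frac{\sum_{i\in\ZZ}e^{-(i(i-1)/2+iq)/\rho}}{\prod_{i\ge1}(1-e^{-i/\rho})^3},
\end{equation}
where the second form is Jacobi's triple product, and put $\cL(q,0)=T(q)$. Each factor of the first product contributes the perspective of a convex function, so $\cL$ is convex. Since $\varphi(x)=x_-+\varphi(|x|)$, we have
\begin{gather}
\cL(q,\rho)=T(q)+\rho\sum_{i\in\ZZ}\varphi(|q+i|/\rho)+\rho\sum_{i\ge1}\psi(i/\rho),\label{Lsum}\\
T(q)+\psi(1)\rho\lfloor\rho\rfloor\le\cL(q,\rho)\le T(q)+C(\rho+\rho^2).\label{Lbound}
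\end{gather}

Let $\lambda\in2\cS$ be the colour densities and $\gamma\in\RR^N$ the fields. On the strip $0\le\xi\le2$, $r\in\RR$, put
\[
d(\xi)=\sum_k\min(\xi,\lambda_k)-\xi,\qquad f(\xi,r)=\#\{k:\lambda_k>\xi,\ \gamma_k>r\}.
\]
We call a function $\nu(\xi,r)$ \emph{admissible} if it is of Sobolev class $H^1$ on bounded parts of the strip, is nonincreasing in $r$, and for some $r_0$ equals $0$ for $r\ge r_0$ and $d(\xi)$ for $r\le-r_0$. With $q=f-\partial_\xi\nu$ and $\rho=-\partial_r\nu$, define
\begin{equation}\label{G}
I(\nu)=\iint\Big[\cL(q,\rho)-b\,\one_{\xi>1}\,(q-\one_{r<0})\Big]d\xi\,dr,\qquad
G(b|\lambda,\gamma)=-\inf_{\nu\text{ admissible}}I(\nu).
\end{equation}
The integrand vanishes for large $|r|$. This is a convex problem for one scalar function. The rank enters only through the step function $f$ and the piecewise linear function $d$.

\begin{theorem}\label{th:field}
The function $G$ is finite and continuously differentiable in $b\in(0,1)$. If $m=n$, $\tau=n\gamma$ and $|\ell_k-n\lambda_k|\le1$ for all $k$, then
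\begin{equation}\label{F}
\lim_{n\to\infty}\frac{\log\Lambda}{n^2}=F(\lambda,\gamma):=\log a+\frac{\partial}{\partial b}G(b|\lambda,\gamma).
\end{equation}
\end{theorem}

Let $\Omega$ be a rectangle with integer sides and lower left corner at the origin. A \emph{profile} is a Lipschitz map $h:\Omega\to\RR^N$ with $h(0,0)=0$ and $\nabla h=(\partial_xh,\partial_yh)\in\cS^2$ almost everywhere. Profiles form a compact set. A configuration $H$ on $n\Omega$ gives the profile $H(n\,\cdot)/n$ by bilinear interpolation.

\begin{theorem}\label{th:bc}
For $(s,t)\in\cS^2$ define the surface tension
\begin{equation}\label{sigma}
\sigma(s,t)=\sup_{\gamma\in\RR^N}\big(\gamma\cdot t-F(s+t,\gamma)\big).
\end{equation}
It is a continuous function. Let $\partial_n$ be any boundary conditions on $n\Omega$ such that $\partial_n(n\,\cdot)/n$ converges uniformly to a function $h_0$. Then
\begin{equation}\label{vp}
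\lim_{n\to\infty}\frac{\log Z(\partial_n)}{n^2}=-\min_h\iint_\Omega\sigma(\nabla h)\,dx\,dy,
\end{equation}
where $h$ runs over the profiles with boundary values $h_0$. The random profile satisfies a large deviation principle with speed $n^2$. The rate of such an $h$ is $\iint\sigma(\nabla h)$ minus the minimum, and all other profiles have infinite rate.
\end{theorem}

\section{Dual Bethe vector and leading eigenvalue}\label{sec:dual}

In this section the $b_j$ are arbitrary in $[0,1)$, and all $\ell_k$ are smaller than $L$.

\subsection{A convex energy}

For $0\le j\le L$ put $d_j=\sum_k\min(j,\ell_k)-j$. Then $d_0=d_L=0$, $d_{L-1}=1$, and for $0<j<L$ we have $d_j\ge1$ and
\begin{equation}\label{bal}
d_{j-1}+d_{j+1}+\#\{k:\ell_k=j\}=2d_j .
\end{equation}
Consider particles arranged in rows, with real positions $r^j_1>\dots>r^j_{d_j}$ in row $j$. Put
\[
S_j=\sum_pr^j_p,\qquad J_j=S_{j-1}-S_j+\sum_{k:\,\ell_k\ge j}\tau_k\quad(1\le j\le L).
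\]
Thus $J_L$ is the position of the only particle of row $L-1$. The energy is $\cE=\cE_0+\sum_jb_jJ_j$, where
\begin{multline}\label{E0}
\cE_0=\sum_{j}\sum_{p,p'}\log2\cosh\frac{r^j_p-r^{j+1}_{p'}}2
+\sum_k\sum_p\log2\cosh\frac{r^{\ell_k}_p-\tau_k}2\\
-2\sum_j\sum_{p<p'}\log2\sinh\frac{r^j_p-r^j_{p'}}2 .
\end{multline}

\begin{theorem}\label{th:finite}
The function $\cE$ is strictly convex and attains its minimum. In the sector $\ell$, the matrix $K$ has an eigenvector with positive entries, and its eigenvalue is
\begin{equation}\label{eig}
e^{J_L}\prod_{j=1}^{L-1}(1-b_j),
\end{equation}
where $J_L$ is evaluated at the minimum. In the homogeneous case \eqref{hom},
\begin{equation}\label{Lam}
\Lambda=a^{mn}e^{J},\qquad J=\sum_{j>m}J_j .
\end{equation}
\end{theorem}

For example, take $N=L=2$, $m=n=1$ and $\tau=0$. There is one particle, it satisfies $\tanh(r/2)=b$, and \eqref{eig} equals $1+b$, as it should.

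We first write the energy in a local form. For a level $r\in\RR$ put
\[
\nu_j(r)=\#\{p:r^j_p>r\},\quad f_j(r)=\#\{k:\ell_k\ge j,\ \tau_k>r\},\quad q_j=f_j-\nu_j+\nu_{j-1}.
\]
Then $q_j(r)=\one_{r<0}$ for large $|r|$, and
\begin{equation}\label{Jint}
J_j=\int(q_j(r)-\one_{r<0})\,dr .
\end{equation}
In \eqref{E0} use $\log2\cosh(x/2)=|x|/2+\varphi(|x|)$ and $-2\log2\sinh(x/2)=-x+\psi(x)$. Write each distance as the measure of the set of levels that separate the two points. By \eqref{bal}, the level $r$ then contributes $\frac12\sum_j(\nu_j-\nu_{j-1})^2-\sum_jf_j(\nu_j-\nu_{j-1})$, up to a term independent of the particles. Since $\sum_jq_j=\sum_jf_j$, we obtain $\cE_0=\cH+\text{const}$, with
\begin{multline}\label{H}
\cH=\int\sum_jT(q_j(r))\,dr+\sum_{j,p,p'}\varphi(|r^j_p-r^{j+1}_{p'}|)\\
+\sum_{j,\,p<p'}\psi(r^j_p-r^j_{p'})+\sum_{k,p}\varphi(|r^{\ell_k}_p-\tau_k|).
\end{multline}
All terms of $\cH$ are nonnegative.

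If $|r|>\max_k|\tau_k|$, the numbers $q_j-\one_{r<0}$ add up to zero. As $T(q)\ge q_-+(q-1)_+$, it follows that
\begin{equation}\label{tail}
\sum_j(q_j-\one_{r<0})_+=\sum_j(q_j-\one_{r<0})_-\le\sum_jT(q_j).
\end{equation}
Such a level therefore contributes at least $(1-\max b_j)\sum_jT(q_j)$ to $\cH+\sum b_jJ_j$. This is at least $1-\max b_j$ when some particle lies beyond the level. Hence $\cE\to\infty$ when a particle escapes to infinity, and also when two particles of a row collide.

Every term of \eqref{E0} is convex. The terms $\log\cosh$ are strictly convex in their arguments, and they connect every particle to some fixed point $\tau_k$. So $\cE$ is strictly convex and has a unique minimum. For the rest of this section the particles sit at this minimum.

\subsection{The Bethe vector}

Introduce
\begin{equation}\label{roots}
v^j_p=(-1)^je^{-r^j_p},\qquad z_k=(-1)^{\ell_k-1}e^{-\tau_k},\qquad \kappa_j=j+b_j .
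\end{equation}
Let $\bar v^j$ be the set of roots of row $j$, and $\bar v$ the disjoint union of these sets. Let $C(v,v')$ be $2$ for roots in the same row, $-1$ for roots in adjacent rows, and $0$ otherwise. For $v=\pm e^{-r}$ and $v'=\pm e^{-r'}$, the ratio $2v/(v-v')$ equals $1-\coth\frac{r-r'}2$ if the signs agree and $1-\tanh\frac{r-r'}2$ if they differ. Using \eqref{bal}, we can therefore write $\partial\cE/\partial r^j_p=0$ as
\begin{equation}\label{BE}
\sum_{v'\ne v}\frac{C(v,v')}{v-v'}-\sum_{k:\,\ell_k=j}\frac1{v-z_k}=\frac{\kappa_j-\kappa_{j+1}}v,\qquad v\in\bar v^j .
\end{equation}
Terms with $C=0$ are omitted, here and below. These are the Bethe equations of the trigonometric $gl(L)$ Gaudin model on
\[
W=\textstyle\bigwedge^{\ell_1}\RR^L\otimes\dots\otimes\bigwedge^{\ell_N}\RR^L .
\]
We denote by $\mathbf e_1,\dots,\mathbf e_L$ the basis of $\RR^L$, by $\mathbf e_I$ their increasing wedge products, and by $E_{ij}$ the generators of $gl(L)$. A word $w$ in the sector $\ell$ is identified with $\bigotimes_k\mathbf e_{I_k}$, where $I_k=\{j:w_j=k\}$. These vectors form a basis of the subspace of $W$ of weight $(1,\dots,1)$.

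Attach to the roots commuting variables $\eps_v$ with $\eps_v^2=0$, and write $\eps^{\bar u}=\prod_{v\in\bar u}\eps_v$. Define a lower unitriangular $L\times L$ matrix $\omega(z)$ by
\begin{equation}\label{omega}
\omega_{il}(z)=\delta_{il}+\sum_{v\in\bar v^l}\frac{\eps_v\,\omega_{i,l+1}(v)}{v-z},
\end{equation}
and put
\[
\Phi_k=\omega(z_k)\mathbf e_1\wedge\dots\wedge\omega(z_k)\mathbf e_{\ell_k},\qquad
\Phi=\Phi_1\otimes\dots\otimes\Phi_N,\qquad \Psi=[\eps^{\bar v}]\,\Phi .
\]
The brackets extract a coefficient. By Lemma~\ref{lem:prod}, the only poles of $\Phi_k$ in $z_k$ are the roots of row $\ell_k$, whose sign is opposite to that of $z_k$. So $\Phi_k$ is well defined, and identities proved for generic $z_k$ remain valid at the values \eqref{roots}.

The choice of the $d_j$ gives $\Psi$ the weight $(1,\dots,1)$. Its component $\Psi_w$ is a sum over the ways to distribute the roots among the colours, with $\min(j,\ell_k)-\#(I_k\cap[1,j])$ roots of row $j$ going to colour $k$. These numbers are nonnegative and add up to $d_j$, so the sum is not empty. By Lemma~\ref{lem:prod}, every term is nonzero and has the sign of $\prod_{v\in\bar v}v$. Hence \emph{all components of $\Psi$ are nonzero and have the same sign.}

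\subsection{Exchange relations}

Let $M=\omega(0)$. For a polynomial function $P$ on lower unitriangular matrices put
\[
\<P\>=[\eps^{\bar v}]\,P(M)\Phi\in W .
\]
Extend $P$ to nearby matrices by $P(M'B)=P(M')\prod_iB_{ii}^{\kappa_i}$, where $B$ is upper triangular. For $X\in gl(L)$ define the polynomial $\nabla_XP(M')=\frac d{d\alpha}P(e^{\alpha X}M')|_{\alpha=0}$. It is the derivative of $P$ in the direction $M'(M'^{-1}XM')_<$, plus $\sum_i\kappa_i(M'^{-1}XM')_{ii}\,P$. Here the index $<$ denotes the strictly lower triangular part. The next lemma is the usual statement that a Gaudin Bethe vector is singular.

\begin{lemma}\label{lem:sing}
If $X$ is strictly upper triangular, then $X\<P\>=-\<\nabla_XP\>$.
\end{lemma}

\begin{proof}
We have $[\nabla_X,\nabla_Y]=-\nabla_{[X,Y]}$, so the matrices $X$ that satisfy the identity for all $P$ form a Lie algebra. It suffices to take $X=E_{j,j+1}$. Put
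\begin{equation}\label{D}
g_j(z)=\omega_{j+1,j}(z)=\sum_{v\in\bar v^j}\frac{\eps_v}{v-z},\qquad
D_j=\sum_{v\in\bar v^j}\sum_{v'\ne v}\frac{C(v,v')}{v'-v}\,\eps_v\,\eps_{v'}\frac{\partial}{\partial\eps_{v'}} .
\end{equation}
The operator $D_j$ is a derivation of the algebra generated by the $\eps_v$. Lemma~\ref{lem:key} gives
\[
X\Phi=\Big(D_j+\sum_{k:\,\ell_k=j}g_j(z_k)\Big)\Phi,\qquad
\nabla_XP(M)=\big(D_j+(\kappa_j-\kappa_{j+1})g_j(0)\big)P(M).
\]
Therefore $X\<P\>+\<\nabla_XP\>$ equals
\[
\sum_{v\in\bar v^j}\Big(\sum_{v'\ne v}\frac{C(v,v')}{v'-v}+\sum_{k:\,\ell_k=j}\frac1{v-z_k}+\frac{\kappa_j-\kappa_{j+1}}v\Big)[\eps^{\bar v\setminus v}]\,P(M)\Phi,
\]
which vanishes by \eqref{BE}.
\end{proof}

Let $\eta=(\eta_1,\dots,\eta_L)$ be the last row of $M^{-1}$, so that $\eta_L=1$. We regard the $\eta_i$ also as polynomial functions of $M$. Define
\[
\Theta_j=\sum_{i\ge j}E_{Li}\<\eta_i\>,\qquad\text{so that}\quad\Theta_L=\Psi .
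\]
For $i<L$, the weight of $\<\eta_i\>$ has $2$ in place $i$, $0$ in place $L$ and $1$ elsewhere. Hence all $\Theta_j$ have weight $(1,\dots,1)$, and $E_{jL}\<\eta_i\>=0$ for $i<L$. For $j<L$ this gives
\[
E_{jL}\Theta_{j+1}=\sum_{i>j}E_{ji}\<\eta_i\>=-\Big\<\sum_{i>j}\nabla_{E_{ji}}\eta_i\Big\>.
\]

We compute the last sum. The derivative part of $\nabla_X$ sends $\eta$ to $-\eta X+(\eta X)_L\,\eta$, so it contributes $-(L-1-j)\eta_j$. The other part contributes
\[
\sum_{p\ge j}\kappa_p(M^{-1})_{pj}\sum_{i>j}\eta_iM_{ip}=(\kappa_L-\kappa_j)\eta_j,
\]
because the inner sum is $\delta_{pL}$ for $p>j$ and $-\eta_j$ for $p=j$. The total is $(1-b_j)\eta_j$. Thus $E_{jL}\Theta_{j+1}=-(1-b_j)\<\eta_j\>$, and
\begin{equation}\label{exch}
(1-b_j)\Theta_j=(1-b_j-E_{Lj}E_{jL})\,\Theta_{j+1}.
\end{equation}

Next we identify $\Theta_1$. Let $v_*$ be the root of row $L-1$. Each $\eta_i$ with $i<L$ is divisible by $\eps_{v_*}$, so the product of two of them vanishes. Therefore $\Theta_1=[\eps^{\bar v}]\,U\Phi$, where $U=1+\sum_{i<L}\eta_iE_{Li}$ acts as a group element. Multiplication by $U$ replaces the last row of $\omega(z)$ by $\pi(z)=\eta\,\omega(z)$. We have $\pi_L=1$, and $\pi_l(0)=0$ for $l<L$. So \eqref{omega} gives
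\[
\frac{\pi_l(z)}z=\sum_{v\in\bar v^l}\frac{\eps_v}{v-z}\,\frac{\pi_{l+1}(v)}v\qquad(l<L).
\]
By descending induction, $\pi_l(z)=z\,\omega_{Ll}(z)/v_*$ for $l<L$. The last column of $\omega$ does not enter $\Phi$. Hence
\begin{equation}\label{twist}
(\Theta_1)_w=\frac{z_{w_L}}{v_*}\,\Psi_w .
\end{equation}

\begin{proof}[End of the proof of Theorem~\ref{th:finite}]
Realize $W$ by anticommuting variables $\theta_{k,j}$, with $E_{ij}=\sum_k\theta_{k,i}\,\partial/\partial\theta_{k,j}$, and put
\[
|w\>_j=\sgn(w)\;\theta_{w_1,1}\cdots\theta_{w_{j-1},j-1}\;\theta_{w_j,L}\;\theta_{w_{j+1},j}\cdots\theta_{w_L,L-1}.
\]
Then $|w\>_L=\bigotimes_k\mathbf e_{I_k}$. For any two colours $k,k'$,
\[
(1-b_j-E_{Lj}E_{jL})\,\theta_{k,j}\theta_{k',L}=-(\theta_{k,L}\theta_{k',j}-b_j\,\theta_{k',L}\theta_{k,j}).
\]
So the operator in \eqref{exch} has the matrix $-\check R_{j,j+1}(b_j)$ from the basis $|w\>_{j+1}$ to the basis $|w\>_j$. Iterating \eqref{exch}, we find
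\[
\prod_j(1-b_j)\;\Theta_1=(-1)^{L-1}\sum_{w'}\big(\check R_{12}(b_1)\cdots\check R_{L-1,L}(b_{L-1})\Psi\big)_{w'}\,|w'\>_1 .
\]
If $w_L=k$ and $w'=w_Lw_1\dots w_{L-1}$, then $|w\>_L=(-1)^{\ell_k-1}|w'\>_1$. By \eqref{twist} and \eqref{roots}, the coefficient of $|w'\>_1$ in $\Theta_1$ is $(-1)^{L-1}e^{J_L-\tau_k}\Psi_w$. Comparing the two expressions shows that $\Psi$ is an eigenvector of $K$ with the eigenvalue \eqref{eig}. One of $\pm\Psi$ is positive and $K$ is nonnegative, so this eigenvalue is the spectral radius.

To obtain \eqref{Lam}, it remains to show that $b_j=b_{j+1}$ implies $J_j=J_{j+1}$. Consider the rational function
\[
\frac{\Pi(z,\bar v^{j-1})\,\Pi(z,\bar v^{j+1})\prod_{k:\,\ell_k=j}(z-z_k)}{z\,\Pi(z,\bar v^j)^2}.
\]
Since $\kappa_j-\kappa_{j+1}=-1$, equations \eqref{BE} say that its residues at the points of $\bar v^j$ vanish. By \eqref{bal} it behaves as $1/z$ at infinity, so its residue at $0$ is $1$. Taking absolute values gives $S_{j-1}+S_{j+1}+\sum_{\ell_k=j}\tau_k=2S_j$, which is $J_j=J_{j+1}$.
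\end{proof}

If some $\ell_k$ equals $L$, there are no particles and $J=n\tau_k$, so \eqref{Lam} holds in this case too.

\section{Thermodynamic limit}\label{sec:limit}

We now prove Theorem~\ref{th:field}. The sum $\sum_jJ_j$ does not depend on the particles, so in the case \eqref{hom} minimizing $\cE$ amounts to minimizing $\cH-bJ$. Put
\[
G_n(b)=-n^{-2}\min(\cH-bJ).
\]
This is a convex function of $b$. By \eqref{Lam}, $n^{-2}\log\Lambda-\log a$ is a subgradient of it. The entries of $K^n$ are polynomials in $a$ and $b$ of degree at most $n^2$ with nonnegative coefficients. Hence these subgradients are Lipschitz on compact subsets of $(0,1)$, uniformly in $n$. If $G_n$ converges pointwise, the limit is therefore of class $C^1$ and the derivatives converge. So Theorem~\ref{th:field} follows from the next statement.

\begin{prop}
The infimum of $I$ is finite, and $n^{-2}\min(\cH-bJ)\to\inf I$.
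\end{prop}

\subsection{Upper bound}

By \eqref{Lbound}, $I$ is continuous under $H^1$ convergence of admissible functions with a common $r_0$. We use this to regularize an admissible $\nu$. Mollify it in $r$, and apply in $\xi$ the Dirichlet heat semigroup at time $\epsilon$. The result $\nu_\epsilon$ is smooth and nonincreasing in $r$. For some $r_0>\max|\gamma_k|$ it equals $0$ for $r\ge r_0$ and a function $d_\epsilon(\xi)$ for $r\le-r_0$. We have $d_\epsilon\le d$ because $d$ is concave.

Let $\zeta(r)$ decrease linearly from $1$ to $0$ on $[-r_0,r_0]$ and be constant outside. The functions
\[
(1-\epsilon)\nu_\epsilon+\big(d-(1-\epsilon)d_\epsilon\big)\zeta
\]
are admissible and tend to $\nu$ in $H^1$. So we may assume that $\nu$ is Lipschitz, is $C^1$ outside finitely many lines, and has $\rho>0$ on $(0,2)\times(-r_0,r_0)$. The only exception is $d=0$. Then $\nu=0$, and the construction below applies with no particles in this window.

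Define $r^j_p$ by $\nu(j/n,r^j_p/n)=p/n$ for all $p\le d_j$ with $p<n\,d(j/n)$. This leaves $O(1)$ particles in each row, which we place at $-nr_0-1,-nr_0-2,\dots$ Then $\nu_j(r)=n\nu(j/n,r/n)+O(1)$. The $q_j$ are bounded, and the spacings in each row are bounded below. So the energy per unit area of the $(j,r)$ plane is bounded, the pair interactions have uniformly exponential tails, and the last sum in \eqref{H} is $O(1)$.

Consider a point of the window near which $\nu$ is $C^1$ and $f$ is constant. Near the corresponding lattice point, the rows are asymptotically arithmetic progressions:
\[
r^j_p-r^j_{p+i}\to i/\rho,\qquad r^{j-1}_p-r^j_{p+i+f}\to(q+i)/\rho .
\]
Outside a vanishing fraction of the levels, $q_j(r)$ takes only the values $\lfloor q\rfloor$ and $\lceil q\rceil$, with mean $q$. So the mean of $T(q_j)$ tends to $T(q)$, and the energy per unit area tends to \eqref{Lsum}. By dominated convergence and \eqref{Jint}, $n^{-2}(\cH-bJ)\to I(\nu)$.

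\subsection{Lower bound}

Now let the particles sit at the minimum. We work along a subsequence that realizes the lower limit, and we pass to further subsequences freely.

\emph{Compactness.} Use \eqref{tail} for $|r|>n\max|\gamma_k|$, and $|q|\le T(q)+1$ for the other levels. This gives $J\le\cH+O(n^2)$. Together with the upper bound, it shows that $\cH$ and $\cH-bJ$ are both $O(n^2)$.

Let $\nu^{(n)}(\xi,r)$ be equal to $\nu_j(nr)/n$ at $\xi=j/n$ and linear in $\xi$ in between. Let $q^{(n)}(\xi,r)=q_{\lceil n\xi\rceil}(nr)$. The $q^{(n)}$ are bounded in $L^2$ on bounded sets, hence so are the $\partial_\xi\nu^{(n)}$. Also, the $\nu^{(n)}$ are bounded and monotone in $r$. So we may assume that
\begin{itemize}
\item $\nu^{(n)}\to\nu$ locally in $L^1$, with $0\le\nu\le d$;
\item $q^{(n)}\to q=f-\partial_\xi\nu$ weakly in $L^2$ on bounded sets;
\item the measures $n^{-2}\sum_{j,p}\delta_{(j/n,\,r^j_p/n)}$ converge to the measure $\rho=-\partial_r\nu$.
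\end{itemize}
We regard each part of $n^{-2}\cH$ as a measure on the strip, placing the energy of a pair at the rescaled position of its first particle. These measures have bounded mass, and we may assume that those used below converge. Let $\chi\ge0$ be a smooth test function with compact support in the open strip. Put $\chi_j(r)=\chi(j/n,r/n)$. Its Lipschitz constant is $O(1/n)$. We set $r^j_p=+\infty$ for $p\le0$ and $r^j_p=-\infty$ for $p>d_j$.

\emph{Pairs in one row.} For $\alpha>0$ let $\psi_*(\alpha)=\inf_{x>0}(\psi(x)+\alpha x)$. For finite $y$ and $y'<y$,
\begin{equation}\label{cal1}
\chi_j(y)\psi(y-y')+\alpha\int_{y'}^y\chi_j\ge\psi_*(\alpha)\chi_j(y)-O(1/n).
\end{equation}
To see this, keep only the part of the integral within distance $\psi_*(\alpha)/\alpha$ of $y$, and replace $\chi_j$ there by $\chi_j(y)$.

Fix $i\ge1$ and sum \eqref{cal1} over the pairs $(y,y')=(r^j_p,r^j_{p+i})$. In each row, a level is covered by at most $i$ of the intervals. So the limiting energy measure $\mu_i$ of these pairs satisfies
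\[
\mu_i\ge\psi_*(\alpha)\rho-\alpha i\,d\xi\,dr .
\]
Since $\psi_*(\alpha)\to\infty$ as $\alpha\to\infty$, the measure $\rho$ has no singular part. Taking the supremum over rational $\alpha$, we find that the density of $\mu_i$ is at least $\rho\psi(i/\rho)$.

\emph{Pairs in adjacent rows.} Let $\chi$ be supported in an open rectangle where $f$ is constant. For $0<\alpha<1$ let $\varphi_*(\alpha)=\inf_x(\varphi(x)+\alpha x)$. Put $\alpha'=\alpha$ if $y\ge y'$ and $\alpha'=1-\alpha$ otherwise. Then
\[
\varphi(|y-y'|)+\alpha'|y-y'|=\varphi(y-y')+\alpha(y-y').
\]
As before, it follows that for finite $y$ and any $y'\in[-\infty,\infty]$,
\begin{equation}\label{cal2}
\chi_j(y)\varphi(|y-y'|)+\alpha'\Big|\int_{y'}^y\chi_j\Big|\ge\varphi_*(\alpha)\chi_j(y)-O(1/n).
\end{equation}

Fix $i\in\ZZ$ and take $(y_p,y'_p)=(r^{j-1}_p,r^j_{p+i+f})$. At each level in the support of $\chi_j$,
\[
\sum_{p\in\ZZ}(\one_{y_p>r}-\one_{y'_p>r})=q_j(r)+i,
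\]
and all nonzero terms of this sum have the same sign. So the integral terms in \eqref{cal2} add up to at most $\int\chi_j\,[(q_j+i)_-+\alpha(q_j+i)]\,dr$.

Let $T_i$ be the term of index $i$ in the definition \eqref{funcs} of $T$. Let $\mu'_i$ be the limiting measure of the energy of these pairs together with $T_i(q^{(n)})\,d\xi\,dr$. Weak convergence gives
\[
\mu_i'\ge\big[\varphi_*(\alpha)\rho-\alpha(q+i)+\one_{i<0}\,(q+i)\big]d\xi\,dr .
\]
Taking the supremum over $\alpha$, we find that the density of $\mu'_i$ is at least $T_i(q)+\rho\varphi(|q+i|/\rho)$.

\emph{Summation.} The measures $\mu_i$ and $\mu'_i$ come from disjoint nonnegative parts of $\cH$, and their lower bounds add up to \eqref{Lsum}. In particular $\rho\in L^2$ on bounded sets, by \eqref{Lbound}. Let $\iota(r)$ be the integral over $\xi$ of the integrand in \eqref{G}. By \eqref{tail}, the levels with $|r|>n\max|\gamma_k|$ contribute nonnegatively to $\cH-bJ$. Hence, for every $r_0>\max|\gamma_k|$,
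\[
\liminf n^{-2}(\cH-bJ)\ge\int_{-r_0}^{r_0}\iota(r)\,dr .
\]

The argument that gave \eqref{tail} also shows that for $|r|>\max|\gamma_k|$,
\[
\int|q-\one_{r<0}|\,d\xi\le2\int T(q)\,d\xi,\qquad \iota(r)\ge(1-b)\int T(q)\,d\xi .
\]
So $\iota$ is integrable, and there are levels $r_1\to+\infty$ along which $\int T(q)\,d\xi\to0$. Along them $\sup_\xi\nu(\xi,r_1)\to0$ as well. Replace $\nu$ above $r_1$ by $(r_1+1-r)_+\,\nu(\xi,r_1)$. By \eqref{Lbound}, the new layer contributes $o(1)$ to $I$. Treat $d-\nu$ in the same way near $r=-\infty$. This produces admissible functions on which $I$ tends to $\int\iota$. Hence $\inf I\le\liminf n^{-2}(\cH-bJ)$. The proposition and Theorem~\ref{th:field} are proved. \qed

\section{Arbitrary boundary conditions}\label{sec:bc}

The first two subsections are valid for arbitrary positive weights. They use Appendix~\ref{app:row}, which shows that boundary values with unit steps extend to a configuration exactly when they are \emph{ordered}, that is,
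\begin{equation}\label{ord}
H(x,0)\le H(x,n),\qquad H(0,y)\le H(m,y)\qquad\text{for all }x,y .
\end{equation}

\subsection{Nearly linear boundary conditions}

Consider boundary conditions on $m\times n$ rectangles, where $n\to\infty$ and $m/n$ stays in a compact subset of $(0,\infty)$. We say that such a sequence has \emph{slope} $(s,t)\in\cS^2$ if it stays within $\delta=o(n)$ of the linear map $sx+ty$. Every slope occurs, for instance for configurations of the form $H(x,y)=H(x,0)+H(0,y)$.

\begin{prop}\label{prop:local}
There is a function $\hat\sigma$ on $\cS^2$ such that $-(mn)^{-1}\log Z(\partial)\to\hat\sigma(s,t)$ along every sequence of slope $(s,t)$.
\end{prop}

\begin{proof}
Let $\sigma^-\le\sigma^+$ be the infimum and the supremum of the limit points over all such sequences. Both are finite. We prove that they are equal by induction on $N$, distinguishing three cases.

\emph{Case 1: all $s_k$ and $t_k$ are positive.} This includes $N=1$. Let $c_0$ be the smallest of these numbers. Boundary values within $\delta$ of $sx+ty$ are ordered as soon as both sides of the rectangle are at least $2\delta/c_0$.

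Take a large $m'\times n'$ block with boundary condition $\partial'$ and error $\delta'$, from a sequence that realizes $\sigma^-$. Let $\partial$ run through any sequence of slope $(s,t)$. Inside its rectangle, place a periodic array of copies of the block. Separate them by corridors of width $\lceil2(\delta'+2N)/c_0\rceil=o(n')$, and leave an outer frame whose width is $o(n)$ and at least $2(\delta+\delta'+2N)/c_0$. Shift the heights of each copy so that they lie within $\delta'+1$ of $sx+ty$ and have coordinate sum $x+y$.

Join facing corners of neighbouring blocks by paths of unit steps that stay within $N$ of the linear interpolation. In the same way, join the four corners of the array horizontally and vertically to the outer boundary. The complement of the blocks is now cut into rectangles with ordered boundary values, so it can be filled. The blocks can then be filled independently of one another. Letting first $n$ and then $n'$ tend to infinity gives $\sigma^+\le\sigma^-$.

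\emph{Case 2: $s_kt_k=0$ for all $k$.} If $t_k=0$, each column contains at most $2\delta$ $y$-steps of colour $k$. Similarly, if $s_k=0$, each row contains at most $2\delta$ $x$-steps of colour $k$. So all but $o(n^2)$ squares have weight $b$. A configuration is determined by its boundary and by the set of squares of this type. Hence $Z(\partial)=b^{mn}e^{o(n^2)}$.

\emph{Case 3: the remaining slopes.} The model is symmetric under relabelling the colours and under exchanging $x$ and $y$. So we may assume that $t_1=0$ and that $s_kt_k>0$ for some $k$. Put $s'=(s_2,\dots,s_N)/(1-s_1)$ and $t'=(t_2,\dots,t_N)$. We show that $\sigma^-$ and $\sigma^+$ both equal
\begin{equation}\label{rec}
\sigma_*=-s_1\log b+(1-s_1)\,\hat\sigma(s',t'),
\end{equation}
where the last term refers to $N-1$ colours.

A configuration $H$ has $o(n^2)$ $y$-steps of colour $1$, so there are $e^{o(n^2)}$ possibilities for its first coordinate $H_1$. Delete the steps of colour $1$ from each row, that is, put
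\[
\tilde H\big(x-H_1(x,y),\,y\big)=(H_2,\dots,H_N)(x,y).
\]
The rows of $\tilde H$ have unit steps, and the coordinates of $\tilde H(x',y)$ add up to $x'+y$. Moreover $\tilde H(x',y)\le\tilde H(x',y+1)$, because $x-H_1(x,y+1)\le x-H_1(x,y)$. So $\tilde H$ restricts to a configuration with $N-1$ colours on the rectangle of width $m-H_1(m,n)$ and height $n$. Its boundary has slope $(s',t')$.

Given $H_1$ and this restriction, only $O(\delta n)$ steps of $H$ remain to be specified. Apart from $o(n^2)$ squares, $H$ consists of the squares of this restriction, with the same weights, and of $s_1mn$ squares of weight $b$. Summing over the $e^{O(n)}$ boundary conditions of the restriction, we get $\sigma^-\ge\sigma_*$.

For the converse, take a sequence that realizes $\sigma^+$. We omit integer parts. We may assume that $H_1(m/2,0)\ge H_1(0,n/2)$. This is automatic if $s_1>0$. If $s_1=0$, we pass to a subsequence and exchange $x$ and $y$ if necessary.

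By Lemma~\ref{lem:row}(c), we can insert the row $y=n/2$ within $o(n)$ of the linear map, with $H_1(x,n/2)=H_1(x,0)$ for $m/2\le x\le3m/4$. By Lemma~\ref{lem:row}(b), we then insert the columns $x=m/2$ and $x=3m/4$ in the lower half. We obtain four rectangles with boundary conditions of slope $(s,t)$.

In the rectangle $[m/2,3m/4]\times[0,n/2]$, the coordinate $H_1$ of every configuration is independent of $y$. Deleting the columns of squares of colour $1$ is then a bijection onto configurations with $N-1$ colours, and each deleted square has weight $b$. So this rectangle has free energy $\sigma_*$ per square. Hence $\sigma^+\le\frac78\sigma^++\frac18\sigma_*$, that is, $\sigma^+\le\sigma_*$.
\end{proof}

The proposition holds along all sequences, so it has a uniform version. For each slope and each $\epsilon>0$ there is $\epsilon'>0$ such that
\begin{equation}\label{unif}
|n^{-2}\log Z(\partial)+\hat\sigma(s,t)|<\epsilon
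\end{equation}
whenever $n>1/\epsilon'$ and $\partial$ is a boundary condition on the $n\times n$ square within $\epsilon'n$ of $sx+ty$. In particular, $\hat\sigma$ is continuous.

\subsection{The variational principle}

Let $\partial_n$ be as in Theorem~\ref{th:bc}, and let $h$ be a profile with boundary values $h_0$. Let $Z_n(h,\epsilon)$ be the contribution to $Z(\partial_n)$ of the configurations whose profile is within $\epsilon$ of $h$. We claim that
\begin{equation}\label{ldp}
\lim_{\epsilon\to0}\limsup_{n\to\infty}\frac{\log Z_n(h,\epsilon)}{n^2}
=\lim_{\epsilon\to0}\liminf_{n\to\infty}\frac{\log Z_n(h,\epsilon)}{n^2}=-\iint_\Omega\hat\sigma(\nabla h).
\end{equation}

Cut $\Omega$ into squares of side $1/p$, and cut $n\Omega$ into cells along the nearest lattice lines. Applying Lemma~\ref{lem:row}(b) finitely many times, we find a configuration $H^*$ with boundary $\partial_n$ that is within $o(n)$ of $nh(\cdot/n)$ on these lines.

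For each cell, consider $-(p/n)^2\log Z(\partial)$ as $\partial$ runs over the boundary conditions of the cell within $\epsilon n$ of $nh(\cdot/n)$. Take its minimum and its maximum. Pass respectively to the lower and the upper limit in $n$, and then let $\epsilon\to0$. This defines step functions $\sigma_p^-\le\sigma_p^+$ on $\Omega$, bounded uniformly in $p$. Since $h$ is differentiable almost everywhere, Proposition~\ref{prop:local} shows that both tend to $\hat\sigma(\nabla h)$ almost everywhere as $p\to\infty$.

There are $e^{O(n)}$ choices of the heights on the cutting lines, so the first limit in \eqref{ldp} is at most $-\iint\sigma^-_p$. The configurations that agree with $H^*$ on these lines have profiles within $O(1/p)$ of $h$. So for fixed $\epsilon$ and large $p$, the lower limit in $n$ is at least $-\iint\sigma^+_p$. Bounded convergence gives \eqref{ldp}.

A profile with other boundary values has a neighbourhood of zero weight for large $n$. Since profiles form a compact set, \eqref{ldp} implies \eqref{vp} and the large deviation principle, with $\hat\sigma$ in place of $\sigma$. The left side of \eqref{ldp} is upper semicontinuous in $h$, so the minimum is attained.

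\subsection{Identification of the surface tension}

It remains to prove that $\hat\sigma=\sigma$. We first show that
\begin{equation}\label{leg}
F(\lambda,\gamma)=\max_{s+t=\lambda}\big(\gamma\cdot t-\hat\sigma(s,t)\big).
\end{equation}
Given $(s,t)$ with $s+t=\lambda$, choose in the sector $\ell$ boundary conditions of slope $(s,t)$ with equal words on opposite sides. They give diagonal entries of \eqref{Kn}, and $\Lambda$ is at least as large as any diagonal entry. This proves the inequality $\ge$.

Conversely, $\tr K^{np}$ is a sum of at most $N^{2np}$ nonzero terms of the form
\[
e^{pn^2\gamma\cdot t}\prod_{i\in\ZZ/p\ZZ}Z(\partial^i).
\]
Here the top and left words of $\partial^i$ are the bottom and right words of $\partial^{i+1}$. We denote by $s$ and $t$ the average colour frequencies in the bottom words and in the right words, so that $s+t=\ell/n$.

Tile the plane with $n\times n$ squares, and put $\partial^{j-i}$ on the square in column $i$ and row $j$. Adjacent words match, and the resulting heights stay at bounded distance from $sx+ty$. Proposition~\ref{prop:local}, applied to large pieces of this tiling, gives $\prod_iZ(\partial^i)\le e^{-pn^2\hat\sigma(s,t)}$. Since $\Lambda=\limsup_p(\tr K^{np})^{1/p}$, we obtain
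\[
\log\Lambda\le2n\log N+n^2\max_{s+t=\ell/n}\big(\gamma\cdot t-\hat\sigma(s,t)\big).
\]
Together with the continuity of $\hat\sigma$, this proves \eqref{leg}.

Finally, we show that $\hat\sigma$ is convex on each set $s+t=\lambda$. Let $(s,t)$ and $(s',t')$ belong to such a set. By continuity, we may mix both with the uniform slope and assume that all their coordinates are positive. On the unit square consider
\[
h(x,y)=\lambda y+u(x-y),
\]
where $u(0)=0$ and the derivative of $u$ alternates between $s$ and $s'$ on intervals of length $\epsilon$. The gradient of $h$ takes the two given values, each on an area that tends to $1/2$ as $\epsilon\to0$. Also, $h$ is within $O(\epsilon)$ of the linear map with the mean slope.

Lattice approximations of the boundary values of $h$ are ordered for large $n$. Compare the lower bound \eqref{ldp} for their partition functions with the upper bound \eqref{unif} at the mean slope, and let $\epsilon\to0$. This gives midpoint convexity, hence convexity.

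We can now invert the Legendre transform \eqref{leg}, which gives $\hat\sigma=\sigma$. Theorem~\ref{th:bc} is proved. \qed

\section{Conclusion}\label{sec:conc}

We expressed the leading eigenvalue of the rational $gl(N)$ vertex model through the minimum of the convex energy \eqref{E0}, in every sector and for every positive diagonal twist. The continuum limit of this energy gives the free energy in all fields \eqref{F}, the surface tension at all slopes \eqref{sigma}, and the free energy for all fixed boundary conditions \eqref{vp}.

Higher rank differs from the six vertex model in one qualitative respect. For $N\ge3$ and $0<p,p'<1$, two applications of \eqref{rec} give
\[
\sigma\big((1-p)e_1+pe_3,\ (1-p')e_2+p'e_3\big)=-\log b-pp'\log(a/b).
\]
So for $a\ne b$ \emph{the surface tension is not convex}. It cannot be recovered as the Legendre transform of a free energy that depends on the fields alone, and this is why the densities $s+t$ are kept fixed in \eqref{sigma}. Theorem~\ref{th:bc} shows that the random profile concentrates near the set of minimizers. We do not know whether the minimizer is always unique.

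Two other questions remain. We have not solved the convex problem \eqref{G} in closed form. Its Euler--Lagrange equation becomes linear after a hodograph transformation, and this may connect it with the integral equations of the nested Bethe ansatz. Also, our formula covers only the rational weights with $c=a+b$. For trigonometric weights with $c>a+b$ the dual model should be an XXZ chain, and we expect a similar convex problem.

\appendix

\section{Properties of the weight function}\label{app:weight}

Solving \eqref{omega}, we find for $i>l$
\begin{equation}\label{chain}
\omega_{il}(z)=\sum\frac{\eps_{v_l}\cdots\eps_{v_{i-1}}}{(v_l-z)(v_{l+1}-v_l)\cdots(v_{i-1}-v_{i-2})},
\end{equation}
where the sum runs over the chains $v_l\in\bar v^l,\dots,v_{i-1}\in\bar v^{i-1}$. The Bethe equations are not used in this appendix.

\begin{lemma}\label{lem:key}
With the notation \eqref{D},
\[
E_{j,j+1}\,\omega(z)=D_j\omega(z)+\omega(z)\big(E_{j,j+1}+g_j(z)(E_{jj}-E_{j+1,j+1})\big).
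\]
\end{lemma}

\begin{proof}
In components, we must show that
\[
D_j\omega_{il}=\delta_{ij}\,\omega_{j+1,l}-\delta_{l,j+1}\,\omega_{ij}-(\delta_{lj}-\delta_{l,j+1})\,g_j\,\omega_{il}.
\]
For $i\le l$ both sides vanish, so let $i>l$. If the chains in \eqref{chain} meet none of the rows $j-1,j,j+1$, both sides vanish again. Three cases are left.

If $i=j$, the chain ends in row $j-1$. Then $D_j$ multiplies it by $\sum_v\eps_v/(v-v_{j-1})$, which gives $\omega_{j+1,l}$.

If $l=j+1$, the chain starts with some $v'\in\bar v^{j+1}$, and the claim follows from
\[
\frac1{(v-v')(v'-z)}=-\frac1{(v-z)(v'-v)}+\frac1{(v-z)(v'-z)}.
\]

If $l\le j<i$, the chain contains some $v'\in\bar v^j$. It depends on $v'$ through a factor $1/Q(v')$, where $Q$ is a polynomial of degree at most two. The operator $D_j+\delta_{lj}g_j(z)$ multiplies the chain by
\[
\sum_{v\in\bar v^j,\ v\ne v'}\eps_v\Big(\frac2{v'-v}+\frac{Q'(v)}{Q(v)}\Big).
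\]
The terms $(v,v')$ and $(v',v)$ cancel, because $2(Q(v')-Q(v))=(v'-v)(Q'(v)+Q'(v'))$.
\end{proof}

\begin{lemma}\label{lem:prod}
For $0<\ell<L$,
\[
\omega(z)\mathbf e_1\wedge\dots\wedge\omega(z)\mathbf e_\ell=\sum_I\sum_{\bar u}\eps^{\bar u}c(\bar u)\,\mathbf e_I,\qquad
c(\bar u)=\pm\frac{\prod_j\Delta(\bar u^j)^2}{\Pi(\bar u^\ell,z)\prod_j\Pi(\bar u^{j+1},\bar u^j)}.
\]
Here $I$ runs over the subsets of $\{1,\dots,L\}$ of size $\ell$, and $\bar u$ runs over the subsets of $\bar v$ with $\#\bar u^j=\min(j,\ell)-\#(I\cap[1,j])$. The sign $\pm$ depends only on $I$. Suppose that the roots of each row $j$ are distinct and have sign $(-1)^j$, and that $z$ has sign $(-1)^{\ell-1}$. Then $c(\bar u)$ is nonzero and has the sign of $\prod_{v\in\bar u}v$.
\end{lemma}

\begin{proof}
For a set $\bar z$ put $Y_l(\bar z)=\Delta(\bar z)^{-1}\bigwedge_{z'\in\bar z}\omega(z')\mathbf e_l$. Insert \eqref{omega} and expand. The coefficients are Cauchy determinants, with or without a column of ones. Hence
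\[
Y_l(\bar z)=\sum_{\bar u^l\subset\bar v^l}\pm\,\eps^{\bar u^l}\frac{\Delta(\bar u^l)^2}{\Pi(\bar u^l,\bar z)}\times
\begin{cases}Y_{l+1}(\bar u^l),&\#\bar u^l=\#\bar z,\\ \mathbf e_l\wedge Y_{l+1}(\bar u^l),&\#\bar u^l=\#\bar z-1.\end{cases}
\]
No other cardinalities occur, and the signs depend only on the cardinalities. Start from $Y_1(z)$ and iterate. After each step $l<\ell$, bring in the next factor of the wedge product by means of
\[
Y_{l+1}(\bar u^l)\wedge\omega(z)\mathbf e_{l+1}=\pm\Pi(\bar u^l,z)\,Y_{l+1}(\bar u^l\cup z).
\]
This cancels the denominators $\Pi(\bar u^l,z)$ for $l<\ell$ and gives the formula.

Under the sign assumptions, each factor of $c(\bar u)$ is nonzero and has a fixed sign. We determine the overall sign by induction on $\#\bar u$, starting from $c(\emptyset)=1$. If $\bar u\ne\emptyset$, there is $j$ with $j\notin I$ and $j+1\in I$, and then $\bar u^j$ contains some root $v$. Let $|v|\to\infty$. By \eqref{chain},
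\[
\omega=(1+\eps_vv^{-1}E_{j+1,j})\,\omega|_{\eps_v=0}+O(v^{-2}).
\]
Hence $v\,c(\bar u)\to c(\bar u\setminus v)$. The set $\bar u\setminus v$ corresponds to $I$ with $j+1$ replaced by $j$, so the induction hypothesis applies to it.
\end{proof}

\section{Inserting a row}\label{app:row}

\begin{lemma}\label{lem:row}
Let $H$ be given on the boundary of the $m\times n$ rectangle, with steps in $\{e_1,\dots,e_N\}$. Suppose that it is ordered in the sense of \eqref{ord}.
\begin{enumerate}
\item[(a)] $H$ extends to a configuration.
\item[(b)] Suppose that $H$ is within $\delta$ of a Lipschitz map $g$ on the rectangle with $\nabla g\in\cS^2$. Put $\delta_1=2N\delta+1$. For each $0<y<n$ there is an extension whose row $y$ is within $\delta_1$ of $g$. The same holds for columns.
\item[(c)] In (b), let $g=sx+ty$ with $t_1=0$, and let $y\le3n/4$. Suppose that $\min(s_km,t_kn)\ge4(\delta+\delta_1)$ for some $k$. Then we can also arrange that $H_1(x,y)=\max(H_1(x,0),H_1(0,y))$ for $x\le3m/4$.
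\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a criterion. Let $A,B:\{0,\dots,m\}\to\ZZ^N$ be nondecreasing, with $A(0)=B(0)$, $A(m)=B(m)$ and $\sum_k(A_k(m)-A_k(0))=m$. Then a path of unit steps between $A$ and $B$ exists provided that
\begin{equation}\label{hall}
\sum_k\big(A_k(x')-B_k(x)\big)_+\le x'-x\qquad\text{for all }x\le x' .
\end{equation}
Indeed, the step that brings coordinate $k$ to the value $i$ must be given a position $x\in\{1,\dots,m\}$ with $A_k(x-1)<i\le B_k(x)$. These positions form an interval. The left side of \eqref{hall} counts the steps whose interval lies in $(x,x']$. So \eqref{hall} is the condition of Hall's marriage theorem.

(a) Fix $0<y<n$ and put, coordinatewise,
\[
A(x)=\max(H(x,0),H(0,y)),\qquad B(x)=\min(H(x,n),H(m,y)),
\]
except that $A(m)=H(m,y)$ and $B(0)=H(0,y)$. By \eqref{ord} we have $A\le B$.

If $x'<m$, the term of index $k$ in \eqref{hall} is at most $A_k(x')-A_k(x)\le H_k(x',0)-H_k(x,0)$. If $x'=m$ and $x>0$, it equals $B_k(m)-B_k(x)\le H_k(m,n)-H_k(x,n)$. If $x'=m$ and $x=0$, the sum equals $m$. So \eqref{hall} holds.

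Use the resulting path as row $y$. It cuts the rectangle into two rectangles with ordered boundary values. Repeating the construction fills all the rows.

(b) Write $g(x)=g(x,y)$. By monotonicity, $A\le g+\delta$ and $B\ge g-\delta$. Replace $A$ and $B$ by
\[
A'=\max(A,\lceil g-\delta_1\rceil),\qquad B'=\min(B,\lfloor g+\delta_1\rfloor).
\]
This does not change the values at $0$ and $m$, and it preserves the two bounds. Fix $x\le x'$. If all positive terms of \eqref{hall} for $A',B'$ coincide with those for $A,B$, the inequality holds by (a).

Otherwise some positive term has $A'_k(x')=\lceil g_k(x')-\delta_1\rceil$ or $B'_k(x)=\lfloor g_k(x)+\delta_1\rfloor$. This term is at most $g_k(x')-g_k(x)+\delta-(\delta_1-1)$. The term of any other index $k'$ is at most $g_{k'}(x')-g_{k'}(x)+2\delta$. So the sum is at most $x'-x+2N\delta-(\delta_1-1)=x'-x$.

(c) Before passing to $A',B'$, replace $B_1(x)$ by $A_1(x)$ for $x\le3m/4$. The function $B$ stays nondecreasing and at least $A$. We still have $B\ge g-\delta$, because $t_1=0$. The estimates of (a) remain valid, except when $x'=m$ and $0<x\le3m/4$.

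In that case the hypothesis gives $B_k(x)\ge g_k(x)+\delta_1$ for the distinguished colour $k$. So $B'_k(x)=\lfloor g_k(x)+\delta_1\rfloor$. The difference $A'_k(m)-B'_k(x)$ is nonnegative, and the last estimate of (b) applies.
\end{proof}

\end{document}
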